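\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dist}{dist}

\title{The fundamental principle for differential-difference systems}
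\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth solution of a system of linear differential-difference equations with constant coefficients on $\R^n$ is the sum of an absolutely convergent series of exponential polynomial solutions of bounded length. There is no condition on the shifts, the coefficients or the zero set of the symbols. This extends the fundamental principle of Ehrenpreis-Palamodov and the expansions of Berenstein-Taylor and Berenstein-Taylor-Yger to all such systems. We also solve the corresponding interpolation problem in the Paley-Wiener algebra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The fundamental principle of Ehrenpreis \cite{Eh} and Palamodov \cite{Pa} says that every solution of a system of linear partial differential equations with constant coefficients is a superposition of exponential polynomial solutions. It is natural to ask for the same description when the equations are convolution equations. Schwartz \cite{Sc} proved that exponential polynomial solutions are dense for all systems in one variable, and Malgrange \cite{Ma} proved it for one equation in any dimension. In 1975, Gurevich \cite{Gu} showed that even density fails for general systems in several variables.

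Much of the later work concerns differential-difference systems, whose symbols are exponential polynomials. Berenstein-Taylor \cite{BT} established a fundamental principle for convolution systems whose symbols form a complete intersection and satisfy a lower bound called \emph{slow decrease}. Berenstein-Taylor-Yger \cite{BTY} obtained an expansion for two differential-difference equations on $\R^2$ with commensurable shifts and a discrete zero set. Further classes of ideals were studied by Berenstein-Yger \cite{BY86,BY95}, and systems with commensurate time lags by Matsubara-Heo \cite{MH}. For an arbitrary system, the lower bounds behind this approach fail because of small divisors. To our knowledge, the validity of the fundamental principle for all differential-difference systems has remained open. We prove it in this paper.

Consider a system
\begin{equation}\label{eq:system}
\sum_{i=1}^m \gamma_{ij}*u_i=0,\qquad 1\le j\le l,
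\end{equation}
where the $\gamma_{ij}$ are distributions with finite support on $\R^n$ and $u\in C^\infty(\R^n)^m$. A solution is an \emph{exponential polynomial} if it is a finite sum $\sum_s q_s(x)e^{ix\cdot z_s}$, with distinct \emph{frequencies} $z_s\in\C^n$ and non-zero polynomial vectors $q_s$. Its \emph{length} is $\sum_s(1+\deg q_s)$.

\begin{theorem}\label{thm:main}
For every system \eqref{eq:system}, there is an integer $N$ with the following property. Every smooth solution can be written as $u=\sum_{j\ge1}u^{(j)}$, where each $u^{(j)}$ is an exponential polynomial solution of length at most $N$ whose frequencies lie in a ball of radius $1$, and
\[
\sum_{j\geq 1}\|u^{(j)}\|_{C^k(K)}<\infty
\]
for every $k\geq 0$ and every compact set $K\subset\R^n$.
\end{theorem}

It is classical that several frequencies have to be grouped together. Take one equation on $\R$ with symbol $\sin(\pi z)\sin(\pi az)$, where $a$ is a Liouville number. There are pairs of distinct zeros $z_j,z_j'\to\infty$ with $|z_j-z_j'|\le |z_j|^{-j}$. Then $\sum|z_j-z_j'|^{-1/2}(e^{ixz_j}-e^{ixz_j'})$ is a smooth solution with unbounded coefficients.

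We deduce Theorem~\ref{thm:main} from a statement on entire functions. Set
\[
p(z):=|\mathrm{Im}\,z|+\log(2+|z|),
\]
and let $A$ be the algebra of entire functions $g$ on $\C^n$ such that $|g|\le e^{Cp}$ for some $C$, with its inductive limit topology. The Fourier transform $\widehat\gamma(z)=\langle\gamma,e^{-ix\cdot z}\rangle$ identifies the compactly supported distributions with $A$. Let $P$ be the $m\times l$ matrix $(\widehat\gamma_{ij})$. Denote by $I$ the module of all $g\in A^m$ which are sections of the coherent sheaf $P\cO^l$.

\begin{theorem}\label{thm:quotient}
For every system \eqref{eq:system}, the following properties hold.
\begin{enumerate}
\item Let $L$ be a lattice in $\C^n$ and $r>0$ be such that the balls $\B(\alpha,r/2)$, $\alpha\in L$, cover $\C^n$. Let $g_\alpha\in\cO(\B(\alpha,r))^m$ satisfy $\|g_\alpha\|_{L^2}\le e^{Cp(\alpha)}$ and agree modulo $P\cO^l$ on the overlaps. Then there is $g\in A^m$ with $g\equiv g_\alpha$ modulo $P\cO^l$ for all $\alpha$.
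\item The closure of $PA^l$ in $A^m$ is $I$.
\end{enumerate}
\end{theorem}

Assertion (2) amounts to the density of exponential polynomial solutions. The convergent expansion in Theorem~\ref{thm:main} requires assertion (1) as well. The main difficulty is that $PA^l$ need not be closed. For $P=(\sin\pi z,\sin\pi az)$ with $a$ as above, the function $z$ belongs to $I$ but not to $PA^2$. So one cannot proceed by division with bounds, as for differential equations.

Let us describe the proof. We work on a compactification $X$ of $\C^n$, with the sheaf $\cI$ of sections of $P\cO^l$ which have the growth of $A$. No bound is imposed on their coefficients with respect to $P$. Assertion (1) follows from $H^1(X,\cI)=0$. The matrix $P$ is the restriction of an algebraic matrix to the graph of an exponential map. We study the annihilator of the cohomology in the algebraic coordinate ring, and show that it has no minimal prime. If a prime is transverse to the translates of the graph, division with bounds holds at its generic point. If it is tangent, a lemma of Ax \cite{Ax} shows that its generic part meets the graph inside a sparse family of parallel affine subspaces, and we conclude by induction on the dimension. This use of Jacobians and Noetherianity is in the spirit of Kohn's multiplier ideals \cite{Ko}. The system can degenerate arbitrarily fast from one affine subspace to the next. To deal with this, we change the generators of $\cI$ at each step, using the local flattening theorem \cite{HLT}.

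In Section~\ref{sec:sheaves}, we introduce the sheaves and collect some estimates. In Section~\ref{sec:families}, we study analytic families of matrices and obtain the bound $N$, which is not effective. The two types of primes are treated in Section~\ref{sec:primes}. We prove Theorem~\ref{thm:quotient} in Section~\ref{sec:quotient} and Theorem~\ref{thm:main} in Section~\ref{sec:main}.

\section{Tempered sheaves}\label{sec:sheaves}

In this section, we turn growth conditions into local conditions on a compact space. Throughout the paper, $C$ denotes a constant which may change from line to line.

\subsection{The compactification}

Let $E$ be a Hermitian space of dimension at most $n$. A \emph{weight} on $E$ is a Lipschitz plurisubharmonic function $\varphi\ge\log(2+|\cdot|)$. A function is \emph{tempered} on a set if it is bounded there by $e^{C\varphi}$ for some $C$. On the source space $\C^n$, we always use the weight $p$.

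Let $X(E)$ be the Samuel compactification of $E$, i.e., the spectrum of the algebra of bounded uniformly continuous functions. Set $X:=X(\C^n)$. Linear maps extend continuously to these spaces. Suppose that the points of $L\subset E$ are at mutual distances larger than $4\varepsilon$. By Ascoli's theorem, the closure of $L+\overline{\B}(0,\varepsilon)$ is $\beta L\times\overline{\B}(0,\varepsilon)$, where $\beta L$ is the space of ultrafilters on $L$. The \emph{chart} $\beta L\times\B(0,\varepsilon)$ is open, and finitely many charts cover $X(E)$. Thus $X(E)$ has finite covering dimension, and the sheaf cohomology of its closed subsets vanishes above a fixed degree. Every point is of the form $(\cU,0)$ in some chart. When an ultrafilter $\cU$ is given, limits and the words ``almost all'' refer to $\cU$.

For $U\subset X(E)$ open, let $\cA(U)$ be the ring of holomorphic functions on $U\cap E$ which are tempered near each point of $U$. This defines a sheaf, and $\Gamma(X,\cA)=A$. For an $m\times l$ matrix $Q$ of sections of $\cA$, let $\cI(Q)\subset\cA^m$ be the sheaf of sections whose germs at the points of $E$ belong to $Q\cO^l$. It contains $Q\cA^l$ and may be larger. We write $\cI:=\cI(P)$, so that $\Gamma(X,\cI)=I$.

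\begin{definition}
A \emph{centre} consists of a linear surjection $\pi:\C^n\to \C^a$, a uniformly discrete set $L\subset \C^a$ and an ultrafilter $\cU$ on $L$. Its \emph{fibre} is the compact set $Y:=\pi^{-1}(\xi)\subset X$, where $\xi\in X(\C^a)$ is the limit of $\cU$.
\end{definition}

The set $Y$ has a basis of neighbourhoods whose traces on $\C^n$ are the pseudoconvex sets $\pi^{-1}(L'+\B(0,\varepsilon))$, with $L'\in\cU$ and $\varepsilon$ small. On such a set, we define $\zeta=(\zeta_1,\dots,\zeta_a)$ by $\zeta:=\pi-x$ over the ball centred at $x\in L'$. When $a=0$, we have $Y=X$ and $\zeta$ is empty.

\begin{lemma}\label{lem:acyclic}
For the fibre $Y$ of any centre, $H^q(Y,\cA)=0$ for $q>0$.
\end{lemma}

\begin{proof}
Let $\mathcal L^q$ be the sheaf on $X$ of $(0,q)$-forms $\omega$ such that, near each point of $X$, both $\omega$ and $\bar\partial\omega$ are in $L^2(e^{-Cp})$ for some $C$. It is fine, since bounded Lipschitz functions provide partitions of unity on $X$. By the mean value inequality, the kernel of $\bar\partial$ on $\mathcal L^0$ is $\cA$. H\"ormander's theorem \cite[Theorem 4.4.2]{Ho} solves $\bar\partial$ on any pseudoconvex open set, from $L^2(e^{-Cp})$ to $L^2(e^{-(C+4)p})$. Applied to disjoint unions of balls, it shows that $\mathcal L^\bullet$ resolves $\cA$. Applied to the above neighbourhoods of $Y$, it gives the lemma.
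\end{proof}

\subsection{Koszul complexes}

Let $\mathsf C$ be a complex of modules over a commutative ring, and let $f=(f_1,\dots,f_b)$ be elements of the ring. We denote by $K(f;\mathsf C)$ the tensor product of $\mathsf C$ with the Koszul complex of $f$, placed in degrees $-b,\dots,0$. Its cohomology is killed by the ideal $(f)$. For a sheaf $\mathcal F$, the hypercohomology $H^q(Y,K(f;\mathcal F))$ is the cohomology of $K(f;R\Gamma(Y,\mathcal F))$.

\begin{lemma}\label{lem:koszul}
Assume that $h$ kills $H^i(\mathsf C)$ for all $i>q$. Then a power of $h$, with exponent depending only on $b$, kills $H^i(K(f;\mathsf C))$ for $i>q$, as well as the kernel and the cokernel of
\[
H^q(\mathsf C)/(f)H^q(\mathsf C)\longrightarrow H^q(K(f;\mathsf C)).
\]
\end{lemma}

\begin{proof}
For $b=1$, use the exact sequences $0\to H^i(\mathsf C)/fH^i(\mathsf C)\to H^i(K(f;\mathsf C))\to H^{i+1}(\mathsf C)$. The general case follows by induction.
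\end{proof}

\subsection{Non-degenerate zeros}

For a holomorphic map $\Phi$ between spaces of the same dimension, let $Z_\Phi$ be the set of zeros where the Jacobian determinant does not vanish.

\begin{lemma}\label{lem:estimates}
Let $\Omega\subset E$ be open and pseudoconvex, and let $\Omega'\subset\Omega$ be at positive distance from $\partial\Omega$. Let $\Phi:\Omega\to\C^{\dim E}$ be holomorphic and tempered, with Jacobian determinant $J$.
\begin{enumerate}
\item We have $|J|^2\min(1,\dist(\cdot,Z_\Phi))\le e^{C\varphi}|\Phi|$ on $\Omega'$.
\item If $g\in\cO(\Omega)$ and $|g|\le e^{C\varphi}|\Phi|^{n+1}$, then $g=\sum a_i\Phi_i$ with $a_i\in\cO(\Omega)$ tempered on $\Omega'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $z\in\Omega'$ with $J(z)\ne0$. By Cauchy's and Cramer's formulas, the second derivatives of $\Phi$ are bounded by $e^{C\varphi(z)}$ on a ball of fixed radius around $z$, and $\|d\Phi(z)^{-1}\|\le e^{C\varphi(z)}/|J(z)|$. We may assume that $|\Phi(z)|\le e^{-C'\varphi(z)}|J(z)|^2$ for a large constant $C'$. Then $v\mapsto v-d\Phi(z)^{-1}\Phi(v)$ is a contraction of the closed ball of centre $z$ and radius $2\|d\Phi(z)^{-1}\||\Phi(z)|$, and $d\Phi$ is invertible on this ball. The fixed point belongs to $Z_\Phi$, which gives the estimate.

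(2) Skoda's theorem \cite[Th\'eor\`eme 1]{Sk} says that if $s>\dim E-1$, $\psi$ is plurisubharmonic and $\int_\Omega|g|^2|\Phi|^{-2s-2}e^{-\psi}<\infty$, then $g=\sum a_i\Phi_i$ with $\int_\Omega|a|^2|\Phi|^{-2s}e^{-\psi}<\infty$. Take $s=n$ and $\psi=C\varphi$, and use the mean value inequality.
\end{proof}

\begin{lemma}\label{lem:count}
Let $W$ be a finite-dimensional, translation invariant space of entire maps $\C^b\to\C^b$. The number of points of $Z_f$ in a unit ball is bounded independently of $f\in W$ and of the ball.
\end{lemma}

\begin{proof}
We can assume that the ball is centred at $0$ and that $f$ lies in the unit sphere of $W$. The fibres of a linear projection of a compact semianalytic set have a bounded number of connected components \cite{Ga}.
\end{proof}

A set with boundedly many points in each unit ball is a finite union of uniformly discrete sets. We will use this fact together with Lemma~\ref{lem:count}.

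\section{Analytic families of matrices}\label{sec:families}

In this section, $(T,t_0)$ is a germ of a reduced complex space, and $(t_\nu)$ is a family of points converging to $t_0$ along an ultrafilter on some index set. A \emph{base change} is a map of germs $(T',t_0')\to(T,t_0)$, together with lifts $t'_\nu\to t'_0$ of almost all $t_\nu$.

\subsection{Flattening}

We use the local flattening theorem of Hironaka, Lejeune-Jalabert and Teissier \cite{HLT}. Let $V\to T$ be a holomorphic map, and let $K$ be a compact subset of the fibre over $t_0$. The theorem provides finitely many maps $T_j\to T$, each composed of local blow-ups with nowhere dense centres, and compact sets $K_j\subset T_j$ whose images cover a neighbourhood of $t_0$, such that the strict transform of $V$ is flat over $T_j$ at all points lying over $K$. The same holds for a coherent sheaf $\mathcal M$ on $V$: apply the theorem to the space with structure sheaf $\cO_V\oplus\mathcal M$, where $\mathcal M^2=0$.

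Let $y=(y_1,\dots,y_d)$ and $w=(w_1,\dots,w_r)$ be variables, possibly with $d=r=0$. Consider the Noetherian ring
\[
B_T:=\cO_{T\times\C^a,(t_0,0)}[y,w^{\pm1}].
\]

\begin{lemma}\label{lem:flatten}
Let $Q$ be a matrix over $B_T$. After a base change, $T$ is irreducible, and there are a matrix $Q'$ over $B_T$ and a germ $e\in\cO_T$ such that $e(t_\nu)\ne0$ for almost all $\nu$,
\[
e\cdot\im Q'\subset\im Q\subset\im Q',
\]
and $\coker Q'$ is flat over $\cO_T$.
\end{lemma}

\begin{proof}
We use induction on $\dim T$. The germs vanishing at almost all $t_\nu$ form a prime ideal. We replace $T$ by its zero set, the smallest germ containing almost all $t_\nu$. Let $\PP:=(\PP^1)^{d+r}$. Extend $\coker Q$ to a coherent sheaf $\mathcal M$ on the scheme $\PP$ over $\cO_{T\times\C^a,(t_0,0)}$, and apply the flattening theorem to its analytification along $\{(t_0,0)\}\times\PP$. For some $j$, almost all $t_\nu$ lift to $K_j$, and the lifts converge to a point $t_0'$. Let $T'$ be the smallest subgerm of $(T_j,t_0')$ containing almost all lifts. If $\dim T'<\dim T$, we conclude by induction.

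Otherwise, $T'$ is a component of $(T_j,t_0')$. A local equation $e$ of the total exceptional divisor is non-zero on $T'$, hence at almost all lifts. The pull-back of $\mathcal M$ to $T'$, modulo its $e$-power torsion, is analytically flat along $\{(t_0',0)\}\times\PP$. This set contains all closed points of the scheme, where the algebraic and analytic local rings have the same completion. So the algebraic quotient sheaf is flat. We restrict it to $\operatorname{Spec}B_{T'}$ and replace $e$ by a power.
\end{proof}

In particular, $Q(t_\nu,\cdot)$ and $Q'(t_\nu,\cdot)$ generate the same sheaf for almost all $\nu$. We will never need a lower bound for $|e(t_\nu)|$.

\subsection{Division with bounds}

Let $\eta=(\cU,0)$ be a point in a chart of $X$, and assume that the index set is the set $L$ defining the chart. Write $O_T:=\cO_{T\times\C^n,(t_0,0)}$. A germ $g\in O_T$ defines a section of $\cA$ near $\eta$, whose value at $\nu+v$ is $g(t_\nu,v)$.

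\begin{lemma}\label{lem:flat}
Let $Q$ be a matrix over $O_T$ whose cokernel is flat over $\cO_T$, and let $Q_2$ be a matrix whose columns generate $\ker Q$. Consider $Q$ and $Q_2$ as maps between free $\cA$-modules. Then, near $\eta$, the image of $Q$ is $\cI(Q)$ and its kernel is the image of $Q_2$.
\end{lemma}

\begin{proof}
Flatness is an open condition \cite{Fr}, so it is enough to treat the stalks at $\eta$. By flatness, the sequence given by $Q_2$ and $Q$ remains exact at $t=t_0$. By Douady's theorem on privileged neighbourhoods \cite[\S7]{Do}, there are arbitrarily small compact convex polycylinders $K$ around $0$ with the following property: on functions continuous on $K$ and holomorphic inside, this sequence is exact and $Q(t_0)$ has closed range. Hence, for each vector $x$ of such functions, there is $x'$ with
\[
\|x'\|\le C\|x\|\quad\text{and}\quad\|x-Q_2(t_0)x'\|\le C\|Q(t_0)x\|.
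\]
For $t$ close to $t_0$, we get $\|x-Q_2(t)x'\|\le C\|Q(t)x\|+\frac12\|x\|$. Since $Q(t)Q_2(t)=0$, we can iterate. We find that $Q(t)x$ has a preimage of norm at most $3C\|Q(t)x\|$. If $Q(t)x=0$, we find that $x$ has a preimage under $Q_2(t)$ of norm at most $2C\|x\|$. By Cartan's Theorem B, a section of the image sheaf of $Q(t)$ near $K$ is of the form $Q(t)x$. It remains to apply these bounds on the sets $\nu+K$ for almost all $\nu$.
\end{proof}

\begin{lemma}\label{lem:division}
Let $0\to F_s\to\dots\to F_1\to F_0$ be a complex of finite free $O_T$-modules, with differentials $d_j:F_j\to F_{j-1}$, and let $h\in O_T$. Assume that for every $(t,v)$ near $(t_0,0)$ with $h(t,v)\ne0$, its restriction to $\{t\}\times\C^n$ is exact at $v$ in positive degrees. Then, near $\eta$, a power of $h$ kills the homology sheaves of
\begin{equation}\label{eq:augmented}
0\to F_s\otimes\cA\to\dots\to F_1\otimes\cA\to\cI(d_1)\to0.
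\end{equation}
\end{lemma}

\begin{proof}
The hypothesis is stable under base change. By the local criterion for flatness \cite[\S22]{Mat}, it implies that, where $h\ne0$, the complex $F_\bullet$ is exact in positive degrees and its cokernels are flat over $T$.

Fix $j$, and apply Lemma~\ref{lem:flatten} to $d_j$ to get a matrix $d'$. The sheaf $\im d'/\im d_j$ is a subsheaf of $\coker d_j$ killed by $e$. So it vanishes where $h\neq0$. By R\"uckert's Nullstellensatz, there are matrices $U,V$ and an integer $k$ with $d_j=d'V$ and $h^kd'=d_jU$. By Lemma~\ref{lem:flat}, $\cI(d_j)=\cI(d')$ is the image of $d'$. Hence $h^k\cI(d_j)\subset d_j(F_j\otimes\cA)$.

Let $d''$ generate $\ker d'$, and let $x$ be a germ of $F_j\otimes\cA$ with $d_jx=0$. By Lemma~\ref{lem:flat}, we have $Vx=d''x'$ for some $x'$, so
\[
h^kx=(h^k-UV)x+Ud''x'.
\]
The columns of $h^k-UV$ and $Ud''$ lie in the kernel of $d_j$ over $O_T$. By the Nullstellensatz again, a power of $h$ multiplies them into $\im d_{j+1}$.
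\end{proof}

\subsection{Functionals of bounded length}

Let $Q$ be a holomorphic $m\times l$ matrix on a ball $\B$. Denote by $\mathcal T_N(Q,\B)$ the set of linear forms $\tau$ on $\cO(\B)^m$ which vanish on $Q\cO(\B)^l$, satisfy $|\tau(g)|\le\sup_\B|g|$, and factor through the restriction to a finite subscheme of $\B$ of length at most $N$. The next result is a uniform substitute for Noetherian operators.

\begin{proposition}\label{prop:length}
Let $Q$ be a matrix over $O_T$, and set $Q_\nu:=Q(t_\nu,\cdot)$. For every small ball $\B$ centred at $0$, there are $N,C,r>0$ such that the following holds for almost all $\nu$. If $g\in\cO(\B)^m$ and $|\tau(g)|\le1$ for all $\tau\in\mathcal T_N(Q_\nu,\B)$, then $g$ is congruent on $\B(0,r)$, modulo $Q_\nu\cO^l$, to a holomorphic vector bounded by $C$.
\end{proposition}

\begin{proof}
We use induction on $n$. The case $n=0$ is linear algebra. We are free to shrink $\B$. So, by Lemma~\ref{lem:flatten}, we can assume that $\coker Q$ is flat over $T$.

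Let $\rho$ be the generic rank of $Q(t_0,\cdot)$. By flatness, $\coker Q$ is locally free of rank $m-\rho$ at $(t_0,v)$ for generic $v$. Hence all minors of $Q$ of size $\rho+1$ vanish identically. Choose a minor $h$ of size $\rho$ with $h(t_0,\cdot)\not\equiv0$, taking $h=1$ if $\rho=0$. Let $G$ be the adjugate of the corresponding submatrix, completed by zeros to an $l\times m$ matrix. Then $\Theta:=h-QG$ satisfies
\[
\Theta Q=0\quad\text{and}\quad\Theta g\equiv hg\pmod{Q\cO^l}.
\]
At $t=t_\nu$, each component of $g\mapsto(\Theta g)(v)$ is a bounded multiple of an element of $\mathcal T_1(Q_\nu,\B)$. So the hypothesis on $g$ gives $|\Theta g|\le C$.

After a unitary change of coordinates $v=(v',v_n)$, the germ $h$ is a unit times a Weierstrass polynomial in $v_n$, say of degree $c$. Choose a product $\B'\times D\Subset\B$ of a ball and a disc on which Weierstrass division holds, with bounds uniform for $t$ near $t_0$. We can assume that $|h|$ is bounded below near $\B'\times\partial D$. Let $R(g)\in\cO(\B')^{mc}$ be the remainder of $g$, and let $Q'$ be the matrix whose columns are the remainders of the columns of $v_n^jQ$, for $0\le j<c$. If $\tau'\in\mathcal T_{N'}(Q'_\nu,\B')$, then $\tau'\circ R$ is a bounded multiple of an element of $\mathcal T_{cN'}(Q_\nu,\B)$.

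By induction, for $N$ large enough and after shrinking $\B'$, we can therefore write
\[
g\equiv g_0+hg_1\pmod{Q_\nu\cO^l}\quad\text{on }\B'\times D,\qquad |g_0|\le C.
\]
Then $h\,\Theta g_1=\Theta g-\Theta g_0$ is bounded. By the maximum principle in $v_n$, so is $\Theta g_1$. Since $g\equiv g_0+\Theta g_1$, the proof is complete.
\end{proof}

\section{Transverse and tangent primes}\label{sec:primes}

In this section, we fix a centre $(\pi,L,\cU)$ with fibre $Y$. We attach to it a Noetherian ring and divide the relevant primes into two types.

\subsection{The ring of a centre}

Choose linear coordinates $z=(z',y)\in\C^a\times\C^d$ with $\pi(z)=z'$. Let $\Lambda$ be the group generated by the linear forms $\lambda$ such that $e^\lambda$ occurs in $P$. Its quotient by the subgroup of forms vanishing on $\ker\pi$ is free. Let $\mu_1,\dots,\mu_r\in\Lambda$ lift a basis of this quotient, and write $\mu_k(y):=\mu_k(0,y)$.

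Over a small ball centred at $x\in L$, the entries of $P$ are polynomials in $y$ and $w_k^{\pm1}=e^{\pm\mu_k}$, whose coefficients are exponential polynomials in $\zeta$. As $x$ varies, these matrices stay in a finite-dimensional vector space $T$. Multiplying each of them by a non-zero constant does not change $\cI$. So we can assume that they form a bounded family $(t_x)$, converging along $\cU$ to a point $t_0$. The substitution $g\mapsto g(t_x,\zeta,y,e^\mu)$ is a ring homomorphism $B_T\to\Gamma(Y,\cA)$.

We apply Lemma~\ref{lem:flatten} to the tautological matrix. This gives an irreducible germ $T$ and a matrix $Q$ over the domain $B:=B_T$ such that
\[
\coker Q\text{ is flat over }\cO_T\qquad\text{and}\qquad\cI(Q)=\cI\text{ near }Y.
\]
When $L$ is a single point, we take $T$ to be a point and $Q=P$.

Let $\fp$ be a prime of $B$ containing $\zeta$. Denote by $\kappa$ and $\kappa_0$ the residue fields of $\fp$ and $\fp\cap\cO_T$, so that $\kappa=\kappa_0(y,w)$.

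\begin{definition}
The prime $\fp$ is \emph{transverse} if the K\"ahler differentials
\[
\omega_k:=\frac{dw_k}{w_k}-d\mu_k(y),\qquad 1\le k\le r,
\]
are linearly independent in $\Omega_{\kappa/\kappa_0}$. Otherwise, it is \emph{tangent}.
\end{definition}

If $\ker\pi=0$, then $r=0$ and all these primes are transverse.

\subsection{Transverse primes}

\begin{proposition}\label{prop:transverse}
If $\fp$ is transverse, then some element of $B\setminus\fp$ kills $H^q(Y,K(\zeta;\cI))$ for all $q>0$. Moreover, such an element kills the quotient of $H^0(Y,K(\zeta;\cI))$ by the $\Gamma(Y,\cA)$-submodule generated by the columns of $Q$.
\end{proposition}

\begin{proof}
For $g\in B$ and $v=(v',v'')\in\C^a\times\C^d$, define
\[
\theta g:=g(t,\zeta+v',y+v'',we^{\mu(v)}).
\]
Taylor expansion in $v$ gives a homomorphism $\theta:B\to B[[v]]$. Let $\theta_\fp:B\to\kappa[[v]]$ be its reduction. The proof has three steps.

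\medskip\noindent\emph{Step 1: a resolution which is exact along the leaf at $\fp$.}
The map $\theta_\fp$ factors through the local ring $B_0:=B_\fp/(\fp\cap\cO_T)B_\fp$. The sequence $\zeta$ is regular in $B_0$, and $B_0/(\zeta)$ is a localization of $\kappa_0[y,w^{\pm1}]$. So $B_0$ is regular, and it has a regular system of parameters $\zeta,g_1,\dots,g_c$ with $g_i\in\cO_T[y,w^{\pm1}]$.

In the $\kappa$-vector space with basis $dy_j$, $dw_k/w_k$, the forms $dg_i$ are a basis of the kernel of the map to $\Omega_{\kappa/\kappa_0}$. By transversality, they remain independent modulo the $\omega_k$. This says that the linear parts of the series $\theta_\fp g_i$ are independent modulo $v'=\theta_\fp\zeta$. Thus $\theta_\fp$ sends a regular system of parameters of $B_0$ to a regular sequence. By the local criterion for flatness, $\kappa[[v]]$ is flat over $B_0$.

Take a free resolution of $(\coker Q)_\fp$ starting with $Q$. It remains exact over $B_0$, because $\coker Q$ is flat over $\cO_T$. A high syzygy becomes free over $B_0$ and is flat over $\cO_T$, so it is free. Clearing denominators, we obtain a finite free complex $F_\bullet$ over $B$, with $d_1=Q$, such that $\theta_\fp F_\bullet$ is exact in positive degrees.

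\medskip\noindent\emph{Step 2: exactness on a Zariski open set.}
Let $\fa_j\subset B$ be the ideal of minors of $d_j$ of size $\sum_{i\ge j}(-1)^{i-j}\operatorname{rank}F_i$. By the Buchsbaum-Eisenbud criterion \cite[Theorem 1.4.13]{BH}, the image of $F_\bullet$ over a regular local ring is exact in positive degrees if and only if, for each $j$, the image of $\fa_j$ generates the unit ideal or an ideal of height at least $j$.

For $j>n$, we can therefore choose $h_j\in\fa_j\setminus\fp$. For $j\le n$, choose $n-j$ generic complex linear forms in $v$. Together with $\theta_\fp\fa_j$, they generate an ideal of finite colength, say $c_j$. Consider the condition that these forms, $\theta\fa_j$ and $(v)^{c_j+1}$ generate an ideal of colength at most $c_j$. It holds at $\fp$, and it is a lower bound on the rank of a matrix over $B$. So it holds wherever a certain minor $h_j\notin\fp$ does not vanish. By Nakayama's lemma, it implies that the forms and $\theta\fa_j$ alone generate an ideal of finite colength. This gives the required height.

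Set $h:=\prod h_j\notin\fp$. We have shown that $\theta F_\bullet$ is exact in positive degrees over $\C\{v\}$ at every complex point $(t,\zeta,y,w)$ with $(t,\zeta)$ near $(t_0,0)$ and $h\ne0$.

\medskip\noindent\emph{Step 3: passage to tempered functions.}
Write $\eta\in Y$ as a limit of points $z_\nu$ of a uniformly discrete set. The values of $(t_x,\zeta,y,w)$ at $z_\nu$ form a family $\sigma_\nu$ which converges in $T\times\C^a\times(\PP^1)^{d+r}$. Let $e_\infty$ be a local monomial equation, at the limit, of the divisor where some $y_j$ is $\infty$ or some $w_k$ is $0$ or $\infty$. Then $e_\infty(\sigma_\nu)$ defines an invertible section of $\cA$ near $\eta$.

For $k$ large, $e_\infty^k\theta d_j$ and $e_\infty^k\theta h$ are holomorphic in $(\sigma,v)$. By Step 2, Lemma~\ref{lem:division} applies to these matrices and to the function $e_\infty^{k+1}\theta h$. So a power of $h$ kills the homology of \eqref{eq:augmented} near $\eta$. By compactness, one power works on all of $Y$.

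Let $\mathcal F$ be the complex $F_s\otimes\cA\to\dots\to F_1\otimes\cA$, with its last term in degree $0$. A power of $h$ kills the hypercohomology of the cone of $K(\zeta;\mathcal F)\to K(\zeta;\cI)$. The complex $K(\zeta;\mathcal F)$ consists of free $\cA$-modules in non-positive degrees. By Lemma~\ref{lem:acyclic}, its hypercohomology on $Y$ vanishes in positive degrees and is a quotient of $\Gamma(Y,F_1\otimes\cA)$ in degree $0$. The proposition follows.
\end{proof}

\subsection{Tangent primes}

We need the following fact, which is established in the proof of \cite[Theorem 3]{Ax}. Let $\mathcal D$ be a set of derivations of a field $\kappa$ of characteristic $0$, with field of constants $\kappa^{\mathcal D}$. Let $u_k\in\kappa$ and $w_k\in\kappa^*$ satisfy $Dw_k=w_kDu_k$ for all $D\in\mathcal D$. If the $u_k$ are $\mathbb Q$-linearly independent modulo $\kappa^{\mathcal D}$, then the forms $dw_k/w_k-du_k$ are $\kappa$-linearly independent in $\Omega_{\kappa/\kappa^{\mathcal D}}$.

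\begin{proposition}\label{prop:tangent}
Let $\fp$ be tangent. After an integral change of the basis $(\mu_k)$, there is $r_1\ge1$ with the following property. Let $\ell=(\ell_1,\dots,\ell_b)$ be a basis of the complex span of the forms $\mu_1(y),\dots,\mu_{r_1}(y)$, and let $B_1:=\cO_T[\ell,w_1^{\pm1},\dots,w_{r_1}^{\pm1}]$. Then $b\geq 1$, and there are $f_1,\dots,f_b\in\fp\cap B_1$ such that
\[
J:=\det(\partial f_i/\partial\ell_j)\notin\fp.
\]
Here $w_k$ is differentiated as the function $e^{\mu_k}$ of $(z',\ell)$.
\end{proposition}

\begin{proof}
Let $\mathcal D$ be the set of $\kappa_0$-derivations of $\kappa$ which annihilate all $\omega_k$. The vectors $\mathbf k\in\Z^r$ with $\mathbf k\cdot\mu(y)\in\kappa^{\mathcal D}$ form a saturated subgroup. We can assume that it is $\Z^{r_1}\times\{0\}$. Then $\kappa_1:=\kappa_0(\ell,w_1,\dots,w_{r_1})$ is contained in $\kappa^{\mathcal D}$. By Ax's result, the $\omega_k$ with $k>r_1$ are independent in $\Omega_{\kappa/\kappa^{\mathcal D}}$, hence in $\Omega_{\kappa/\kappa_1}$. Since $\fp$ is tangent, we have $r_1\ge1$, and so $b\geq 1$.

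Suppose that the gradients $\partial f/\partial\ell$, for $f\in\fp\cap B_1$, do not span $\kappa_1^b$. Then a non-zero combination of the $\partial/\partial\ell_j$ induces a non-zero $\kappa_0$-derivation of $\kappa_1$ which annihilates $\omega_1,\dots,\omega_{r_1}$. Extend it to $\kappa$. By the above independence, we can add a $\kappa_1$-derivation so that the sum annihilates all $\omega_k$. This gives an element of $\mathcal D$ which is non-zero on $\kappa_1$, a contradiction.
\end{proof}

In this situation, we set
\[
\pi_1:=(\pi,\ell):\C^n\to E_1:=\C^{a+b}\qquad\text{and}\qquad\Phi:=(\zeta,f).
\]
We regard $\Phi$ as a map defined on the open subset $(L'+\B(0,\varepsilon))\times\C^b$ of $E_1$, for some $L'\in\cU$. Its Jacobian determinant is $J$. It is tempered for the weight
\[
p_1:=\log(2+|\cdot|)+\sum_{k\le r_1}|\mathrm{Re}\,\mu_k|,
\]
and $p_1\circ\pi_1\le Cp$. By Lemma~\ref{lem:count}, $Z_\Phi$ is a finite union of uniformly discrete sets.

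\section{Interpolation and density}\label{sec:quotient}

We now prove Theorem~\ref{thm:quotient}. Both assertions are obtained by induction on the dimension of the fibres of $\pi$. Recall that if $\fp$ is a minimal prime over an ideal $\fa$ of a Noetherian ring, then
\begin{equation}\label{eq:minimal}
h_0\,\fp^{k_0}\subset\fa\qquad\text{for some }h_0\notin\fp\text{ and }k_0\ge1.
\end{equation}

\subsection{A vanishing theorem}

\begin{theorem}\label{thm:vanishing}
For every centre, we have $H^q(Y,K(\zeta;\cI))=0$ for $q>0$. In particular, $H^q(X,\cI)=0$ for $q>0$.
\end{theorem}

\begin{proof}
We use induction on $\dim\ker\pi$. Write $H^q:=H^q(Y,K(\zeta;\cI))$, and let $\fa\subset B$ be the annihilator of $\bigoplus_{q>0}H^q$. It contains $\zeta$. Suppose that $\fa\ne B$, and let $\fp$ be a minimal prime over $\fa$. By Proposition~\ref{prop:transverse}, $\fp$ is tangent. This is already a contradiction if $\ker\pi=0$. Let $f,J,\pi_1,\Phi$ be as in Section~\ref{sec:primes}.

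\medskip\noindent\emph{Claim. A power of $J$ kills $H^q(Y,K(\Phi;\cI))$ for all $q>0$.}
\medskip

Assume the claim. Since $\fa\subset\fp$, there is a largest $q>0$ such that no element of $B\setminus\fp$ kills $H^q$. By Lemma~\ref{lem:koszul} and the claim, we have $hH^q\subset(f)H^q\subset\fp H^q$ for some $h\notin\fp$. By \eqref{eq:minimal}, $h_0h^{k_0}$ kills $H^q$. This is a contradiction.

It remains to prove the claim. Let $Y':=\pi_1(Y)\subset X(E_1)$, and consider the sheaves $\mathcal G^j:=R^j(\pi_1|_Y)_*K(\Phi;\cI)$ on $Y'$. Fix $\xi_1\in Y'$, and let $O$ be the ring of germs at $\xi_1$ of $p_1$-tempered holomorphic functions. Then $\mathsf C:=R\Gamma(\pi_1^{-1}(\xi_1),\cI)$ is a complex of $O$-modules. By proper base change, the stalk of $\mathcal G^j$ at $\xi_1$ is $G^j:=H^j(K(\Phi;\mathsf C))$. It is killed by $(\Phi)$. All exponents below are independent of $\xi_1$.

Write $Z_\Phi$ as a finite union of uniformly discrete sets. Let $L_1,\dots,L_s$ be those whose closure contains $\xi_1$. For each of them, $\xi_1$ determines an ultrafilter, hence a centre with fibre $\pi_1^{-1}(\xi_1)$. Let $\zeta^i$ be the coordinates of this centre, and set $\fm_i:=(\zeta^i)\subset O$. Near $\xi_1$, we have
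\[
|\zeta^1|\cdots|\zeta^s|\le C\min(1,\dist(\cdot,Z_\Phi)).
\]
The two parts of Lemma~\ref{lem:estimates} then give
\begin{equation}\label{eq:radical}
(J^2\fm_1\cdots\fm_s)^{n+1}\subset(\Phi).
\end{equation}

If $\xi_1\notin\overline{Z_\Phi}$, then $s=0$ and $J^{2n+2}$ kills every $G^j$. So the sheaf $J^{2n+2}\mathcal G^j$ is supported on $\overline{Z_\Phi}$. This set is a finite union of compact spaces of dimension $0$, and so the sheaf has no higher cohomology. Therefore $J^{2n+2}$ kills $H^i(Y',\mathcal G^j)$ for all $i>0$ and all $j$.

Next, we show by descending induction on $j>0$ that a power of $J$ kills $G^j$. This is clear for large $j$. Since $\dim\ker\pi_1<\dim\ker\pi$, the complex $K(\zeta^i;\mathsf C)$ has no cohomology in positive degrees. The same then holds for
\[
K(\Phi;K(\zeta^i;\mathsf C))=K(\zeta^i;K(\Phi;\mathsf C)).
\]
If a power of $J$ kills $G^{j'}$ for all $j'>j$, Lemma~\ref{lem:koszul} gives $J^kG^j\subset\fm_iG^j$ for some $k$ and all $i$. By \eqref{eq:radical}, a power of $J$ kills $G^j$.

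We have shown that a power of $J$ kills $H^i(Y',\mathcal G^j)$ whenever $i+j>0$. The claim follows from the Leray spectral sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quotient}(1)]
Split $L$ into finitely many cosets $L_i$ of a sparse sublattice. The $g_\alpha$ with $\alpha\in L_i$ define a section of $\cA^m$ on the chart $\beta L_i\times\B(0,3r/4)$. These charts cover $X$, and the sections agree modulo $\cI$. Since $H^1(X,\cI)=0$, the resulting section of $\cA^m/\cI$ lifts to some $g\in A^m$.
\end{proof}

\subsection{Density}

\begin{proof}[Proof of Theorem~\ref{thm:quotient}(2)]
The module $I$ is closed, since the sections of a coherent subsheaf of $\cO^m$ are closed under locally uniform convergence. For an affine subspace $V=\pi^{-1}(x)$, write $\zeta=\pi-x$, and let $I_V$ be the closure of $PA^l+(\zeta)I$. We prove that $I_V=I$ by induction on $\dim V$. The case $V=\C^n$ is the assertion.

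Consider the centre given by $\pi$ and $L=\{x\}$. The ring $R:=B/(\zeta)=\C[y,w^{\pm1}]$ maps to $A$. Let $\fa:=\{g\in R: gI\subset I_V\}$. Suppose that $\fa\ne R$, and let $\fp$ be a minimal prime over $\fa$. We also view it as a prime of $B$.

\medskip\noindent\emph{Case 1: $\fp$ is transverse.}
The complexes $K(\zeta;\cI)$ and $K(\zeta;\cA)$ are defined on $X$ and are exact outside $Y$. So they have the same hypercohomology on $X$ and on $Y$. By Theorem~\ref{thm:vanishing} and Lemma~\ref{lem:acyclic},
\[
H^0(Y,K(\zeta;\cI))=I/(\zeta)I\qquad\text{and}\qquad\Gamma(Y,\cA)/(\zeta)=A/(\zeta).
\]
Proposition~\ref{prop:transverse} gives $h\in R\setminus\fp$ with $hI\subset PA^l+(\zeta)I$. Then $h\in\fa$, which is absurd. In particular, this settles the case $\dim V=0$.

\medskip\noindent\emph{Case 2: $\fp$ is tangent.}
The map $\Phi=(\zeta,f)$ is now defined and tempered on all of $E_1$. Let $I'$ be the closure of $PA^l+(\Phi)I$, and let $\mathfrak b:=\{g\in A:gI\subset I'\}$. This is a closed ideal containing $(\Phi)$. It is enough to find $k$ with $J^k\in\mathfrak b$. Indeed, by iteration, $J^{kk_0}I$ is then contained in the closure of $I_V+\fp^{k_0}I$. By \eqref{eq:minimal}, we get $h_0J^{kk_0}\in\fa\subset\fp$, a contradiction.

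We use a weighted Jacobi interpolation series, compare \cite{BT}. Functions on $E_1$ are identified with their pull-backs by $\pi_1$. For $c\in Z_\Phi$ and $v\in E_1$, write
\[
\Phi(v)=H_c(v)(v-c),\qquad H_c(v):=\int_0^1d\Phi\big(c+t(v-c)\big)\,dt,\qquad e_c:=\det H_c.
\]
Then $e_c(c)=J(c)$, the function $e_c$ vanishes at the other zeros of $\Phi$, and $|e_c(v)|\le e^{C(p_1(v)+p_1(c))}$. By Cramer's rule, the components of $e_c(v)(v-c)$ belong to $(\Phi)A$. The induction hypothesis for $\pi_1^{-1}(c)$ therefore implies that $e_c\in\mathfrak b$. Define
\[
G_c(v):=\frac{1+v\cdot\bar c}{1+|c|^2}\prod_{k\le r_1}e^{\pm\mu_k(v-c)},
\]
where the $k$-th sign is that of $\mathrm{Re}\,\mu_k(c)$. We have $G_c(c)=1$ and $|G_c(v)|\le Ce^{p_1(v)-p_1(c)}$. Since $Z_\Phi$ has boundedly many points in each unit ball, the series $S:=\sum_cG_c^Me_c$ converges in $A$ for $M$ large. Its sum is $p_1$-tempered, belongs to $\mathfrak b$ and equals $J$ on $Z_\Phi$. Hence
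\[
|S-J|\le e^{Cp_1}\min(1,\dist(\cdot,Z_\Phi)).
\]
By Lemma~\ref{lem:estimates}, $(J^2(S-J))^{n+1}$ belongs to $(\Phi)A\subset\mathfrak b$. Thus $J^{3n+3}\in\mathfrak b$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

The pairing $\langle u,\widehat\gamma\rangle:=\sum_i(\gamma_i*u_i)(0)$ identifies $A^m$ with the dual of $C^\infty(\R^n)^m$. The Fr\'echet space $\mathcal S$ of solutions of \eqref{eq:system} is the annihilator of $PA^l$. By Theorem~\ref{thm:quotient}(2), it annihilates $I$. A continuous linear form $\tau$ on $\cO(\C^n)^m$ defines a function $u_\tau$ with components $x\mapsto\tau(e^{ix\cdot z}\mathbf e_i)$, where $(\mathbf e_i)$ is the standard basis of $\C^m$. We have $\langle u_\tau,g\rangle=\tau(g)$. If $\tau\in\mathcal T_N(P,\B(\alpha,1))$, then $u_\tau$ is an exponential polynomial solution of length at most $N$ with frequencies in $\B(\alpha,1)$, and
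\begin{equation}\label{eq:bound}
\|u_\tau\|_{C^k(K)}\le e^{C(k,K)p(\alpha)}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We proceed in three steps.

\medskip\noindent\emph{Step 1: choice of $N$.}
Up to non-zero constants, the matrices $P(\alpha+\cdot)$, $\alpha\in\C^n$, form a bounded family in a finite-dimensional space. So Proposition~\ref{prop:length} applies along every ultrafilter on the index set $\C^n$. By compactness of the space of ultrafilters, there are $N$, $C$ and $r<1$ which work for all $\alpha$. Write $\mathcal T_\alpha:=\mathcal T_N(P,\B(\alpha,1))$. Let $\mathcal H_\alpha$ be the Hilbert space of square integrable holomorphic vectors on $\B(\alpha,r)$, modulo those which are sections of $P\cO^l$. Then
\begin{equation}\label{eq:sampling}
\|g\|_{\mathcal H_\alpha}\le C_0\sup_{\tau\in\mathcal T_\alpha}|\tau(g)|\qquad\text{for all }g\in A^m\text{ and }\alpha\in\C^n.
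\end{equation}

\medskip\noindent\emph{Step 2: localization of the frequencies.}
Choose a lattice $L$ as in Theorem~\ref{thm:quotient}(1). Let $\mathcal E$ be the Fr\'echet space of families $\sigma=(\sigma_\alpha)_{\alpha\in L}$, with $\sigma_\alpha\in\mathcal H_\alpha'$, such that
\[
\|\sigma\|_k:=\sum_\alpha e^{kp(\alpha)}\|\sigma_\alpha\|<\infty\qquad\text{for all }k.
\]
Its dual consists of the families $g_\alpha\in\mathcal H_\alpha$ with $\|g_\alpha\|\le e^{Cp(\alpha)}$ for some $C$. The map $\Sigma:\mathcal E\to\mathcal S$, $\sigma\mapsto\sum u_{\sigma_\alpha}$, is continuous. Every continuous linear form on $\mathcal S$ is given by some $g\in A^m$, and the transpose of $\Sigma$ sends it to the family of classes of $g$.

If all these classes vanish, then $g\in I$, and the form is zero. So the transpose is injective. By Theorem~\ref{thm:quotient}(1), its range is the set of families which agree on the overlaps. This set is weakly closed, because each compatibility condition defines a closed subspace of some $\mathcal H_\alpha\times\mathcal H_\beta$. A continuous linear map of Fr\'echet spaces whose transpose is injective with weakly closed range is surjective \cite[Theorem 37.2]{Tr}. Hence $\Sigma$ is surjective and open.

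\medskip\noindent\emph{Step 3: conclusion.}
Let $\mathcal E_1$ be the Fr\'echet space of families of numbers $c=(c_{\alpha,\tau})$, with $\alpha\in L$ and $\tau\in\mathcal T_\alpha$, such that $\|c\|_k:=\sum e^{kp(\alpha)}|c_{\alpha,\tau}|$ is finite for all $k$. By \eqref{eq:bound}, the series
\[
\Sigma_1(c):=\sum_{\alpha,\tau}c_{\alpha,\tau}u_\tau
\]
converges absolutely in every $C^k(K)$ and defines a continuous map $\mathcal E_1\to\mathcal S$. It has countably many non-zero terms.

By \eqref{eq:sampling} and the bipolar theorem, $u_{\sigma_\alpha}$ belongs to the closed absolutely convex hull of the functions $C_0\|\sigma_\alpha\|u_\tau$, $\tau\in\mathcal T_\alpha$. So, for every $k$, the closure of $\Sigma_1(\{\|c\|_k\le C_0\})$ contains $\Sigma(\{\|\sigma\|_k\le1\})$. By Step 2, the latter is a neighbourhood of $0$ in $\mathcal S$. The usual iteration in the proof of the open mapping theorem now shows that $\Sigma_1$ is surjective. This is the statement of the theorem.
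\end{proof}

\begin{remark}
Sections~\ref{sec:sheaves}--\ref{sec:quotient} only use that $p$ is a weight with $|\mathrm{Re}\,\lambda|=O(p)$ for $\lambda\in\Lambda$. We can therefore take $p=1+|z|$, in which case $A$ is the dual of $\cO(\C^n)$. The same proof gives Theorem~\ref{thm:main} for the entire solutions of differential-difference systems on $\C^n$ with arbitrary complex shifts.
\end{remark}

\end{document}
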